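\documentclass[12pt,oneside,a4paper,leqno]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theoAA}{Theorem}
\renewcommand{\thetheoAA}{\Alph{theoAA}}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{propo}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\action}{\mathcal{A}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\minus}{\smallsetminus}

\begin{document}

\title{Collisionless minimizers for arbitrary symmetry groups\\ of the $n$-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Symmetric minimizers of the $n$-body action are known to be collisionless when the symmetry group has special properties, such as the rotating circle property. We show that for the Newtonian problem, in the plane or in space, no such property is needed. Unless the group forces a collision on every symmetric loop, global minimizers are collisionless. So are local minimizers, if the group is not fully uncoercive. For the other homogeneous potentials we prove the same up to two explicit types of collision, which cannot occur in the plane. The main tool is an averaging estimate over half-circles and half-spheres.
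\end{abstract}

\section{Introduction and main results}

Since the figure-eight orbit of A.~Chenciner and R.~Montgomery \cite{CM}, many periodic solutions of the $n$-body problem have been found by minimizing the action among the loops equivariant under a finite group $G$. For potentials of degree $-\alpha$ with $0<\alpha<2$, collisions have finite action and must be ruled out. C.~Marchal \cite{Mar} (see also \cite{Che}) did this for fixed ends by averaging over a family of variations. D.~L.~Ferrario and S.~Terracini \cite{FT} extended the method to all $\alpha$ and to the groups with the \emph{rotating circle property}.

Ferrario \cite[Theorem A]{F} then enlarged this class by averaging over spheres. Let $G_*$ be the isotropy group of a colliding cluster of a local minimizer. His theorem says that $G_*$ acts non-trivially on the cluster. It also says that, if a transitive component has trivial isotropy, then the image of $G_*$ in $O(3)$ is not a rotation group, a prism group or an antiprism group. The closing remark of \cite{F} asks whether a group which is not \emph{bound to collisions} (that is, which has some collisionless equivariant loop) can have colliding minimizers, local or global.

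The case $n=3$ is treated in \cite{BFT,F3}. For larger $n$ there are results on certain free boundary conditions \cite{Chen}, on choreographies \cite{Yu}, and on Platonic symmetries with equal masses \cite{FGN}. More general potentials are studied in \cite{BFT2}, and the restricted problem in \cite{CY}. To our knowledge the criteria of \cite{FT,F} are still the most general ones for arbitrary groups; compare the recent accounts in \cite{B+,HPW}.

The aim of this article is to remove the conditions on the group. We take $G$ finite, acting in the plane or in space, in an inertial or a uniformly rotating frame. The number of bodies and the masses are arbitrary. Precise definitions are in sections 2 and 3.

\begin{theoAA}\label{thA}
Let $\alpha=1$, and let $G$ be a symmetry group not bound to collisions. Then every global $G$-equivariant minimizer is collisionless. If $G$ has no walls, and in particular if $G$ is not fully uncoercive, then every local $G$-equivariant minimizer is collisionless.
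\end{theoAA}

Here a \emph{wall} is a pair of bodies whose relative position is confined at all times to a line. Theorem~\ref{thA} answers Ferrario's question for global minimizers of the Newtonian problem. For general $\alpha$ we obtain the following.

\begin{theoAA}\label{thB}
Let $0<\alpha<2$, and let $G$ be a symmetry group not bound to collisions. Let $x$ be a global minimizer or, if $G$ has no walls, a local minimizer. Then every colliding cluster of $x$ is \emph{exceptional}:
\begin{itemize}
\item the images in $O(3)$ of the time-preserving subgroup of $G_*$ and of $G_*$ are $D_p\subset D_{2p}$ or $T\subset O$;
\item at the collision time the symmetry confines every body of the cluster, except possibly a central one, to one of the additional half-turn axes.
\end{itemize}
In particular $x$ is collisionless if $G$ is planar, or has a rotation axis, or contains no time reflection. Moreover no transitive component of $G_*$ has trivial isotropy, whatever the image of $G_*$ in $O(3)$.
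\end{theoAA}

For local minimizers the hypothesis on walls cannot be dropped from Theorem~\ref{thB}: Example~\ref{ex:wall} gives a colliding local minimizer for $3/2\le\alpha<2$. Two questions are left open. One is whether such examples exist for smaller $\alpha$, in particular for $\alpha=1$. The other is whether exceptional clusters can collide in a minimizer when $\alpha\ne1$.

The obstacle to averaging is that a reflection may confine the relative displacement of two bodies to a line, where the average can be infinite. We overcome it by displacing all the bodies at once, by the limiting configuration plus a one-sided random vector. The estimate for this vector comes from a factorization of Wiener--Hopf type. For exceptional clusters every constant displacement may fail (Example~\ref{ex:static}), and there we use a time-dependent one.

Section 2 fixes the notation, and section 3 sorts colliding clusters into four types. Section 4 derives a test for minimality from the blow-up technique of \cite{FT}. Section 5 contains the averaging estimate. Theorem~\ref{thB} is proved in section 6 and Theorem~\ref{thA} in section 7. Section 8 is devoted to examples.

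\section{Preliminaries and notation}

We follow the notation of \cite{F}. Fix $0<\alpha<2$ and put
\[
\beta=1-\frac\alpha2\in(0,1),\qquad \gamma=\frac2{2+\alpha}\in\Big(\frac12,1\Big).
\]
Let $X=(\RR^3)^n$, and write $x_{ij}=x_i-x_j$. Let $\TT$ be the time circle and $\Lambda=H^1(\TT,X)$. For $\omega\in\RR^3$ put $\Omega v=\omega\times v$ and
\[
\action_\omega(x)=\int_\TT\Big(\sum_i\frac{m_i}2|\dot x_i+\Omega x_i|^2+\sum_{i<j}\frac{m_im_j}{|x_{ij}|^\alpha}\Big)dt .
\]

A \emph{symmetry group} is a finite group $G$ with orthogonal actions $\tau$ on $\TT$ and $\rho$ on $\RR^3$, and with an action on the indices that preserves the masses. It acts on $X$ by $(gx)_{gi}=\rho(g)x_i$. The space $\Lambda^G$ consists of the loops with $x(\tau(g)t)=gx(t)$. Planar groups are included: add to $\ker\tau$ the reflection in the plane of motion, acting trivially on the indices.

We always assume that $\omega$ is \emph{admissible}, that is, $\rho(g)\Omega=\det\tau(g)\,\Omega\rho(g)$ for all $g$. Then $\action_\omega$ is $G$-invariant. A non-zero admissible $\omega$ is a \emph{rotation axis}. A \emph{local minimizer} is a loop of finite action which minimizes $\action_\omega$ in an $H^1$-neighbourhood in $\Lambda^G$.

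The group is \emph{fully uncoercive} if no admissible $\omega$ makes $\action_\omega$ coercive on the equivariant loops with centre of mass $0$. Subtracting the centre of mass does not increase the action. Hence, if $G$ is not fully uncoercive, some $\action_\omega$ has a global minimizer in $\Lambda^G$.

We need two facts on finite subgroups of $O(3)$ (see the tables in \cite[\S2]{F}).
\begin{itemize}
\item Those containing no plane reflection are the rotation groups $C_p$ ($p\ge1$), $D_p$ ($p\ge2$), $T$, $O$, $Y$, and the antiprism groups $P'_{2p}$ ($p\ge1$). The group $P'_{2p}$ is generated by a rotatory reflection, its rotation subgroup is $C_p$, and $P'_2=\{\pm1\}$.
\item The only inclusions of index $2$ of $D_p$, $T$, $O$ or $Y$ in a rotation group are $D_p\subset D_{2p}$ and $T\subset O$.
\end{itemize}

\section{Walls and transitive components of colliding clusters}

\begin{defi}
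A pair of indices $i\ne j$ is a \emph{wall} of $G$ if the subspace $\{x_{ij}: x\in X^{\ker\tau}\}$ of $\RR^3$ has dimension at most $1$.
\end{defi}

\begin{lemma}\label{walls}
Suppose that $G$ is not bound to collisions and has a wall. Then no $\action_\omega$ has a global minimizer in $\Lambda^G$. In particular $G$ is fully uncoercive.
\end{lemma}

\begin{proof}
Let $y\in\Lambda^G$ be collisionless and let $i,j$ be a wall. The vector $y_{ij}(t)$ stays on an open half-line. Hence the time average $v\in X^G$ of $y$ has $v_{ij}\neq0$.

If $\omega\ne0$, the rotations $e^{t\Omega}$ commute with $\rho(\ker\tau)$. They therefore preserve the line of the wall, which must be $\RR\omega$. In this case replace each $v_k$ by its orthogonal projection on $\RR\omega$. In both cases we get $v\in X^G$ with $v_{ij}\ne0$ and $\Omega v_k=0$ for all $k$.

Let $x\in\Lambda^G$ have finite action. Passing to $x+cv$ changes neither the kinetic term nor the terms of the pairs with $v_{kl}=0$. The remaining terms are positive for $x$ and tend to $0$ as $c\to\infty$. So $x$ is not a global minimizer.
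\end{proof}

Let $x\in\Lambda^G$ have a collision at some time, which we call $0$. A \emph{colliding cluster} is a maximal set $\kk$ of at least two indices with the same position at that time. Put
\[
H=G_*=\{g\in G:\tau(g)0=0,\ g\kk=\kk\},\qquad K=H\cap\ker\tau,\qquad X_\kk=(\RR^3)^\kk .
\]
Then $[H:K]\le2$, and the elements of $H\minus K$ reverse time. We write $H_i$ and $K_i$ for the isotropy groups of an index $i\in\kk$.

\begin{defi}\label{types}
The cluster is \emph{axial} if there is an $H$-invariant plane $P\subset\RR^3$ on which $K$ acts by rotations, and some $y\in X_\kk^H$ has $\Pi y_{ij}\ne0$ for some $i,j$. Here $\Pi$ is the orthogonal projection on $P$.

Suppose instead that $\rho(K)$ is one of $D_p,T,O,Y$. Suppose also that $\rho(K_i)=1$ for all $i\in\kk$, except for at most one \emph{central} index, which is fixed by $H$. Then the cluster is
\begin{description}
\item[chiral] if $\rho(H)\subset SO(3)$ and $\rho(H_i)=1$ for some $i$;
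\item[of mirror type] if $\rho(H)\not\subset SO(3)$ and, for each non-central $i$, the group $\rho(H_i)$ is trivial or generated by a plane reflection;
\item[exceptional] if $\rho(K)\subset\rho(H)$ is $D_p\subset D_{2p}$ or $T\subset O$ and, for each non-central $i$, the group $\rho(H_i)$ is generated by the half-turn about a line $l_i$ which is not an axis of $\rho(K)$.
\end{description}
\end{defi}

\begin{propo}\label{class}
If $G$ is not bound to collisions and has no walls, then every colliding cluster is of one of these four types.
\end{propo}

\begin{proof}
Evaluating a collisionless equivariant loop at time $0$ gives a collisionless $y\in X_\kk^H$. Let $E_i\subset\RR^3$ be the fixed space of $\rho(K_i)$. Every $z\in X^{\ker\tau}$ has $z_i\in E_i$ and $z_i-z_{ki}=(1-\rho(k))z_i$ for $k\in K$. Since there are no walls,
\begin{equation}\label{rank}
k\in K,\ ki\ne i\quad\Longrightarrow\quad\dim(1-\rho(k))E_i\ge2 .
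\end{equation}
So an index with $\dim E_i\le1$ is fixed by $K$, and then $E_i$ is the fixed space of $\rho(K)$. Two such indices would form a wall. Thus $\dim E_i\ge2$ for all indices but at most one. Fix $i$ with $\dim E_i\ge2$.

Suppose that $\rho(K)$ contains the reflection in a plane $P$. By \eqref{rank} it fixes every index, so $E_i=P$ and all the $y_j$ lie in $P$. In particular $P$ is the only mirror of $\rho(K)$, hence it is $H$-invariant. An element of $K$ acting on $P$ as a line reflection would fix $i$ by \eqref{rank}. It would then fix $P$ pointwise, which is absurd. So the cluster is axial.

From now on $\rho(K)$ contains no reflection, so $\dim E_j\ge2$ means $\rho(K_j)=1$.

If $\rho(K)\subset\{\pm1\}$, then $\rho(h)^2=1$ for all $h\in H$, because $\rho(h)^2$ lies in $\rho(K)$ and has determinant $1$. Hence $\rho(H)$ is diagonal in some orthonormal basis. One of the coordinate planes shows that the cluster is axial.

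If $\rho(K)$ is $C_p$ or $P'_{2p}$ with $p\ge2$, let $P$ be the plane orthogonal to its axis. It is $H$-invariant and $K$ rotates it. If $\rho(k)$ is a non-trivial rotation, then $y_i-y_{ki}$ is a non-zero vector of $P$. Again the cluster is axial.

In the remaining case $\rho(K)$ is one of $D_p,T,O,Y$. An index with $\rho(K_j)\ne1$ is the only one fixed by $K$, so it is fixed by $H$. For any other index $j$, the point $y_j$ lies on no axis of $\rho(K)$, since $y$ is collisionless. The group $\rho(H_j)$ has order at most $2$ and fixes $y_j$. So it is trivial, or generated by a reflection, or generated by a half-turn about a line which is not an axis of $\rho(K)$.

If $\rho(H)\not\subset SO(3)$, then all of $H\minus K$ reverses orientation, and the cluster is of mirror type. Otherwise it is chiral or exceptional.
\end{proof}

\section{Local variations}

Near time $0$, the substitution $x(t)\mapsto e^{t\Omega}x(t)$ turns $\action_\omega$ into $\action_0$. It preserves equivariance under the isotropy group of that time. All our variations are supported near the orbit of one time, so we may work in this inertial frame. For $z\in X_\kk$ put
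\[
\|z\|^2=\sum_{i\in\kk}m_i|z_i|^2,\qquad U(z)=\sum_{i<j}\frac{m_im_j}{|z_{ij}|^{\alpha}},\qquad L(z)=\tfrac12\|\dot z\|^2+U(z).
\]
We use the following known facts from \cite[\S\S4--7]{FT}. For $\alpha=1$ the asymptotic estimates go back to Sundman and Sperling \cite{Sp}.

\begin{propo}[Ferrario--Terracini]\label{blowup}
Let $x$ be a local minimizer.
\begin{enumerate}
\item[(a)] Consider an open interval containing no time fixed by a time reflection of $G$. If it contains a collision time, then it contains an isolated one.
\item[(b)] Let $0$ be an isolated collision time and $\kk$ a colliding cluster. Then $|\dot x_i(t)|=O(|t|^{\gamma-1})$ for $i\in\kk$. Along some sequence $\lambda\to0^+$, the paths $x_i^\lambda(t)=\lambda^{-\gamma}(x_i(\lambda t)-x_i(0))$, $i\in\kk$, converge uniformly on compact sets to
\[
\bar q(t)=|t|^\gamma s^\pm\qquad(\pm t\ge0).
\]
The configurations $s^\pm\in X_\kk$ are collisionless and satisfy $\frac12\gamma^2\|s^\pm\|^2=U(s^\pm)$.
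\end{enumerate}
\end{propo}

By equivariance $s^\pm\in X_\kk^K$, and $s^-=hs^+$ for $h\in H\minus K$. The next lemma is the blow-up argument of \cite{FT}, in the form we need.

\begin{lemma}\label{test}
In the situation of \ref{blowup}(b), let $\varphi\in H^1_{\rm loc}(\RR,X_\kk^K)$ be bounded, with $\varphi(-t)=h\varphi(t)$ for $h\in H\minus K$. Suppose that for each pair $i\neq j$ either $\varphi_{ij}\equiv0$ or $\bar q_{ij}+\varphi_{ij}$ never vanishes. Then
\[
\liminf_{b\to\infty}\int_{-b}^b\big(L(\bar q+\varphi)-L(\bar q)\big)dt\ge0 .
\]
\end{lemma}

\begin{proof}
Let $\varphi^b$ be continuous, equal to $\varphi$ on $[-b,b]$, zero for $|t|\ge2b$, and affine in between. For large $b$ it satisfies the same hypotheses as $\varphi$. The times $b\le|t|\le2b$ contribute $O(b^{\gamma-1})$ to
\[
J_b=\int_\RR\big(L(\bar q+\varphi^b)-L(\bar q)\big)dt .
\]
So it is enough to show that $J_b\ge0$ for large $b$.

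Add $\lambda^\gamma\varphi^b(t/\lambda)$ to the bodies of $\kk$, and transport this variation by $G$ to the $[G:H]$ images of the collision. We obtain a loop in $\Lambda^G$. It tends to $x$ in $H^1$ as $\lambda\to0$, because $\gamma>1/2$. The interactions between different clusters change by $O(\lambda^{1+\gamma})$. Hence the action changes by
\[
[G:H]\,\lambda^{2\gamma-1}\Big(\int_{-2b}^{2b}\big(L(x^\lambda+\varphi^b)-L(x^\lambda)\big)dt+o(1)\Big),
\]
and this is non-negative for small $\lambda$.

By \ref{blowup}(b), $\dot x^\lambda\to\dot{\bar q}$ weakly in $L^2(-2b,2b)$, so the kinetic part of the integral converges. For a pair with $\varphi_{ij}\not\equiv0$, the term $|x_{ij}^\lambda+\varphi^b_{ij}|^{-\alpha}$ converges uniformly, and Fatou's lemma applies to $|x^\lambda_{ij}|^{-\alpha}$. Thus the upper limit of the integral is at most $J_b$.
\end{proof}

For $e,\delta\in\RR^3$ with $e\ne0$ define, as in \cite{FT},
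\[
S(e,\delta)=\int_0^\infty\big(|t^\gamma e+\delta|^{-\alpha}-|t^\gamma e|^{-\alpha}\big)dt .
\]
We set $S(e,\delta)=+\infty$ when $\delta$ is a negative multiple of $e$; this is automatic if $\alpha\ge1$. Adapting a term of \cite{F}, we call $\delta\in X_\kk^H$ a \emph{V-variation} if $\Phi^+(\delta)+\Phi^-(\delta)<0$, where
\[
\Phi^\pm(\delta)=\sum_{i<j}m_im_j\,S(s^\pm_{ij},\delta_{ij}).
\]
By \ref{test} with $\varphi\equiv\delta$, a cluster of a local minimizer at an isolated collision has no V-variation. If $H\ne K$, then $\Phi^+=\Phi^-$ on $X_\kk^H$.

\section{Averaging over half-circles and half-spheres}

Suppose that $\delta$ is not a negative multiple of $e$. The substitutions $u=t^\gamma$ and $r=1/u$ give
\begin{equation}\label{Sforms}
\begin{aligned}
\gamma S(e,\delta)&=\int_0^\infty\big(|ue+\delta|^{-\alpha}-|ue|^{-\alpha}\big)u^{\alpha/2}du\\
&=\int_0^\infty\big(|e+r\delta|^{-\alpha}-|e|^{-\alpha}\big)\frac{dr}{r^{1+\beta}} .
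\end{aligned}
\end{equation}
In particular $S$ is positively homogeneous of degree $\beta$ in $\delta$. The last bracket is at least $-C_e\min(1,r|\delta|)$. So for a random $\delta$ with $\EE|\delta|^\beta<\infty$, the expectation $\EE S(e,\delta)$ exists in $(-\infty,+\infty]$ and Fubini's theorem applies.

\begin{lemma}\label{mono}
\begin{enumerate}
\item[(a)] If $S(e,\delta)<\infty$, then $S(e,e+\delta)<S(e,\delta)$.
\item[(b)] Let $\Pi$ be the orthogonal projection on a plane containing $\delta$. If $\Pi e=0$, then $S(e,\delta)\le0$, strictly if $\delta\ne0$. Otherwise
\[
S(e,\delta)\le\big(|\Pi e|/|e|\big)^{\alpha+2}S(\Pi e,\delta).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Shift $u$ by $1$ in \eqref{Sforms}. The boundary term at infinity vanishes, so
\[
\gamma\big(S(e,\delta)-S(e,e+\delta)\big)=\int_0^\infty|ue+\delta|^{-\alpha}\big(u^{\alpha/2}-(u-1)_+^{\alpha/2}\big)du>0 .
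\]

(b) The first claim is clear. For fixed $z$, the function $w\mapsto(w^{-2/\alpha}+z^2)^{-\alpha/2}$ has the non-increasing derivative $(1+z^2w^{2/\alpha})^{-1-\alpha/2}$, so it is concave. Take $z=|e-\Pi e|$. Bound its value at $w=|\Pi e+r\delta|^{-\alpha}$ by its tangent line at $w=|\Pi e|^{-\alpha}$, and insert this in \eqref{Sforms}.
\end{proof}

\begin{defi}
Let $m\in\{2,3\}$. A linear map $A\colon\RR^m\to\RR^3$ is \emph{balanced} if its two largest singular values are equal.
\end{defi}

The zero map and the conformal maps of $\RR^2$ onto a plane are balanced. So are the following maps.

\begin{lemma}\label{balanced}
If $\Theta,\Theta'\in SO(3)$ and $a,a'\ge0$, then $a\Theta-a'\Theta'$ is balanced.
\end{lemma}

\begin{proof}
The matrix $a-a'\Theta^{-1}\Theta'$ is normal, with eigenvalues $a-a'$ and $a-a'e^{\pm\ii\phi}$. Moreover $|a-a'e^{\pm\ii\phi}|\ge|a-a'|$.
\end{proof}

Let $W$ be a standard Gaussian vector in $\RR^m$. Let
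\[
N=(1,C)\in\RR\times\RR^{m-1},
\]
where $C$ is a standard Cauchy vector, that is, $\EE e^{\ii\langle\eta,C\rangle}=e^{-|\eta|}$. The vector $C$ has a density, and $\EE|C|^\beta<\infty$. By homogeneity, averaging $S$ over $N$ is a weighted average over a half-circle or a half-sphere. For $m=2$ the weight is $(\cos\phi)^{-\beta}$ on $|\phi|<\pi/2$.

Part (a) below is a Gaussian form of the circle and sphere estimates of \cite{FT,F}. Part (b) is the new estimate.

\begin{propo}\label{average}
Let $A$ be balanced and $e\ne0$.
\begin{enumerate}
\item[(a)] If $A\ne0$, then $\EE\,S(e,AW)<0$.
\item[(b)] $\EE\,S(e,AN)\le0$ and $\EE\,S(e,e+AN)<0$.
\end{enumerate}
\end{propo}

\begin{proof}
The second inequality of (b) follows from the first and \ref{mono}(a), and the first is trivial for $A=0$. So we may assume, by homogeneity, that $AA^{\top}$ has eigenvalues $a_1=a_2=1\ge a_3\ge0$. As $A$ has rank at least $2$, almost surely neither $AW$ nor $AN$ lies in $\RR e$. Thus \eqref{Sforms} applies.

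For $\varepsilon\ge0$ and $(x,\varepsilon)\neq0$ put
\[
f_\varepsilon(x)=(|x|^2+\varepsilon^2)^{-\alpha/2}=\frac1{\Gamma(\alpha/2)}\int_0^\infty u^{\alpha/2-1}e^{-u(|x|^2+\varepsilon^2)}du ,
\]
and let $\mathcal H_tf(x)=\EE f(x+\sqrt{2t}\,AW)$. In coordinates that diagonalize $AA^\top$,
\[
\mathcal H_t\,e^{-u(|x|^2+\varepsilon^2)}
=e^{-u\varepsilon^2}\prod_{k=1}^3\frac{e^{-ux_k^2/(1+4uta_k)}}{\sqrt{1+4uta_k}}
\le\frac{e^{-u(|x|^2+\varepsilon^2)/(1+4ut)}}{1+4ut}.
\]
Integrate in $u$, taking $u/(1+4ut)$ as the new variable. This gives
\begin{equation}\label{heat}
\mathcal H_tf_\varepsilon(x)-f_\varepsilon(x)\le\frac1{\Gamma(\alpha/2)}\int_0^\infty u^{\alpha/2-1}e^{-u(|x|^2+\varepsilon^2)}\chi(4ut)\,du ,
\end{equation}
where $\chi(t)=(1-t)^{\beta-1}-1$ for $t<1$ and $\chi(t)=-1$ for $t>1$.

A primitive of $(1-t)^{\beta-1}t^{-1-\beta}$ is $-\beta^{-1}(1/t-1)^\beta$. This yields the first of the relations
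\begin{equation}\label{chi}
\int_0^\infty\chi(t)\frac{dt}{t^{1+\beta}}=0,\qquad\int_0^\infty\chi(t)\frac{dt}{t^{1+\beta/2}}<0 .
\end{equation}
The second follows from the first, since $\chi(t)(t^{\beta/2}-1)<0$ for $t\ne1$. Both integrals converge absolutely.

By \eqref{Sforms}, $\EE S(e,AW)$ is a positive multiple of $\int_0^\infty(\mathcal H_tf_0-f_0)(e)\,t^{-1-\beta/2}dt$. So (a) follows from \eqref{heat} and \eqref{chi}.

Now let $\varepsilon>0$. The same two formulas give
\[
F(x):=\int_0^\infty(f_\varepsilon-\mathcal H_tf_\varepsilon)(x)\frac{dt}{t^{1+\beta}}\ \ge0\qquad\text{for all }x\in\RR^3 .
\]
Write $f_\varepsilon(x)=\int e^{\ii\langle\xi,x\rangle}\hat f(\xi)\,d\xi$. From the Gaussian representation, $\hat f$ is positive, is $O(|\xi|^{\alpha-3})$ at $0$, and decays exponentially. Put
\[
A^\top\xi=(\eta_1,\eta'),\qquad\psi(\xi)=|\eta'|-\ii\eta_1 .
\]
For $t>0$ the characteristic functions of $tAN$, $-tAN$ and $\sqrt{2t}\,AW$ are $e^{-t\psi}$, $e^{-t\bar\psi}$ and $e^{-t|\psi|^2}$ respectively. For $\operatorname{Re}z>0$ we have
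\[
\int_0^\infty(1-e^{-tz})\frac{dt}{t^{1+\beta}}=c\,z^\beta,\qquad\int_0^\infty e^{-tz}t^{\beta-1}dt=\Gamma(\beta)z^{-\beta},
\]
with $c=\Gamma(1-\beta)/\beta$. Hence $F(x)=c\int e^{\ii\langle\xi,x\rangle}|\psi|^{2\beta}\hat f\,d\xi$. The factorization $\psi^\beta=\bar\psi^{-\beta}|\psi|^{2\beta}$ now gives
\begin{align*}
\int_0^\infty\EE\big(f_\varepsilon(e)-f_\varepsilon(e+tAN)\big)\frac{dt}{t^{1+\beta}}
&=c\int e^{\ii\langle\xi,e\rangle}\psi^\beta\hat f\,d\xi\\
&=\frac1{\Gamma(\beta)}\int_0^\infty\EE F(e-tAN)\,t^{\beta-1}dt\ \ge0 .
\end{align*}
Fubini's theorem applies because $|\psi|^{2\beta}|\eta'|^{-\beta}\hat f$ is integrable: $\eta'$ is a non-zero linear function of $\xi$, and $\beta<1$.

Finally, $f_\varepsilon(e+v)-f_\varepsilon(e)\ge-C_e\min(1,|v|)$ uniformly in $\varepsilon$. Letting $\varepsilon\to0$, Fatou's lemma gives $\EE S(e,AN)\le0$.
\end{proof}

\section{Clusters with a V-variation}

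In \ref{chiral}--\ref{mirror} we are in the situation of \ref{blowup}(b). When $H\ne K$ we put $q=\frac12(s^--s^+)$. Then
\begin{equation}\label{q}
s^++q\in X_\kk^H,\qquad q\in X_\kk^K,\qquad hq=-q\quad(h\in H\minus K).
\end{equation}
The first case is due to Ferrario \cite[\S5]{F}.

\begin{propo}\label{chiral}
A chiral cluster has a V-variation.
\end{propo}

\begin{proof}
Let $\rho(H_i)=1$. Put $\delta_{gi}=\rho(g)W$ for $g\in H$, and $\delta_j=0$ outside the orbit of $i$. Then $\delta\in X_\kk^H$. By \ref{balanced}, each $\delta_{jk}$ is the image of $W$ under a balanced map, and not all of these maps vanish. So $\EE\,\Phi^\pm(\delta)<0$ by \ref{average}(a).
\end{proof}

\begin{propo}\label{axial}
An axial cluster has a V-variation.
\end{propo}

\begin{proof}
Let $P$, $\Pi$ and $y$ be as in \ref{types}. Identify $P$ with $\mathbb C$, so that $K$ acts complex-linearly on $P^\kk$.

Suppose first that all of $H$ acts on $P$ by rotations; this is the rotating circle case of \cite{FT}. Then $\delta=(W_1+\ii W_2)\Pi y$ lies in $X_\kk^H$, and $\EE\,\Phi^\pm(\delta)<0$ by \ref{average}(a).

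Otherwise the elements of $H\minus K$ act antilinearly on $P^\kk$. If $\Pi s^+_{ij}=0$ for all pairs, then $\Pi y$ is a V-variation by \ref{mono}(b). If not, put
\[
\delta=\Pi s^++(1+\ii C)\,\Pi q .
\]
By \eqref{q} and antilinearity, both $\Pi(s^++q)$ and $\ii\Pi q$ are fixed by $H$. Hence $\delta\in X_\kk^H$.

For each pair, $\delta_{ij}=\Pi s^+_{ij}+AN$, where $A$ is multiplication by the complex number $\Pi q_{ij}$. This map is balanced. By \ref{mono}(b) and \ref{average}(b) we get $\EE S(s^+_{ij},\delta_{ij})\le0$, with strict inequality when $\Pi s_{ij}^+\ne0$. So $\EE\,\Phi^-(\delta)=\EE\,\Phi^+(\delta)<0$.
\end{proof}

\begin{propo}\label{mirror}
A cluster of mirror type has a V-variation.
\end{propo}

\begin{proof}
Here $gq=\det\rho(g)\,q$ for all $g\in H$. Let $e_1,e_2,e_3$ be the standard basis, and put $J_g=\operatorname{diag}(\det\rho(g),1,1)$. In each transitive component of $H$ choose an index $i$, and a rotation $\Theta_i$ with $|q_i|\Theta_ie_1=q_i$. Define
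\[
A_{gi}=|q_i|\,\rho(g)\Theta_iJ_g\qquad(g\in H).
\]

This is well defined. If $q_i=0$ there is nothing to check. If $q_i\ne0$, then $i$ is not central. For $g\in H_i$, the map $\rho(g)$ is then the identity or a reflection sending $q_i$ to $-q_i$. In both cases $\rho(g)\Theta_iJ_g=\Theta_i$.

Each $A_j$ is a non-negative multiple of a rotation, and $A_je_1=q_j$. The configurations $(A_je_2)_j$ and $(A_je_3)_j$ are fixed by $H$. By \eqref{q}, the formula
\[
\delta_j=s_j^++A_jN
\]
therefore defines an element of $X_\kk^H$. Since $\delta_{jk}=s^+_{jk}+(A_j-A_k)N$, statements \ref{balanced} and \ref{average}(b) give $\EE\,\Phi^-(\delta)=\EE\,\Phi^+(\delta)<0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thB}]
By \ref{walls}, in both cases $x$ is a local minimizer and $G$ has no walls. By \ref{class}, \ref{test} and \ref{chiral}--\ref{mirror}, every cluster at an isolated collision time is exceptional. Such a cluster has $H\ne K$, so its time is one of the finitely many fixed by a time reflection. By \ref{blowup}(a) there are no collisions at other times. Hence all collision times are isolated, and all colliding clusters are exceptional.

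If $G$ is planar, then $\rho(K)$ contains a reflection. If $G$ has a rotation axis, then all rotations in $\rho(K)$ are about that axis. If $G$ has no time reflection, then $H=K$. In none of these cases can a cluster be exceptional. Finally, every index of an exceptional cluster has non-trivial isotropy.
\end{proof}

\section{Exceptional clusters for the Newtonian potential}

In this section $\alpha=1$, and $Z$ is uniformly distributed on the unit sphere of $\RR^3$. We recall the classical potentials of a spherical shell and of a conducting disc. If $\Pi$ is the orthogonal projection on a plane, then
\begin{equation}\label{classical}
\EE\frac1{|x+Z|}\le\frac1{|x|},\qquad\EE\frac1{|\Pi(x+Z)|}=\arcsin\min\Big(1,\frac1{|\Pi x|}\Big).
\end{equation}

Our variation spreads each body over a segment of its line $l_i$, and then opens the segment into Marchal's sphere through a family of spheroids. Let $l$ be a line through $0$, with orthogonal projection $Q$, and put
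\[
M_l(w)=(2-w)Q+w(1-Q),\qquad0\le w\le1 .
\]

\begin{lemma}\label{spheroid}
Let $z\colon[0,1]\to\RR^3$ be continuous. Let $\Pi$ be the orthogonal projection on a plane not orthogonal to $l$, and let $c\in(0,1]$ be the length of the projection of a unit vector of $l$. Then
\begin{align*}
\text{\rm(a)}\quad&\EE\int_0^1\frac{dw}{|z(w)+M_l(w)Z|}\le2\log2,\\
\text{\rm(b)}\quad&\EE\int_0^1\frac{dw}{|\Pi(z(w)+M_l(w)Z)|}\le\frac\pi2\log\frac2c+c-0.24\,c^2 .
\end{align*}
If $a\in\RR^3$ and $e=|\Pi a|\in(0,1]$, then
\[
\text{\rm(c)}\quad\EE\int_1^\infty\Big(\frac1{|\Pi(ua+Z)|}-\frac1{ue}\Big)\sqrt u\,du\le\frac2e-\frac\pi3-0.798\,e^{-3/2}.
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be a uniform unit vector, independent of $Z$. For fixed $v$, the number $\langle v,\zeta\rangle$ is uniform on $[-|v|,|v|]$. Hence $\varepsilon^{-1}\mathbb P(|\langle v,\zeta\rangle|<\varepsilon)\to1/|v|$ as $\varepsilon\to0$. Write $M=M_l(w)$ with $w>0$. For the same reason, given $\zeta$, the probability that $|\langle z+MZ,\zeta\rangle|<\varepsilon$ is at most $\varepsilon/|M\zeta|$. By Fatou's lemma,
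\[
\EE|z+MZ|^{-1}\le\EE|M\zeta|^{-1}.
\]
If instead $\zeta$ is uniform on the unit circle of the plane, the limit above is $2/(\pi|\Pi v|)$. We then get
\[
\EE|\Pi(z+MZ)|^{-1}\le\frac\pi2\,\EE|M\zeta|^{-1}.
\]
With $\mu=|Q\zeta|$ we have
\[
\int_0^1\frac{dw}{|M_l(w)\zeta|}=\int_0^1\frac{dw}{\sqrt{w^2+4\mu^2(1-w)}}=\log\Big(1+\frac1\mu\Big).
\]

On the sphere $\mu$ is uniform on $[0,1]$, which gives (a). On the circle $\mu=c|\cos\phi|$ with $\phi$ uniform, which gives the bound
\[
\frac\pi2\log\frac2c+\int_0^{\pi/2}\log(1+c\cos\phi)\,d\phi .
\]
Now $\log(1+t)\le t-(1-\log2)t^2$ on $[0,1]$, and $\frac\pi4(1-\log2)>0.24$. This proves (b).

By \eqref{classical} and the substitution $r=ue$, the left side of (c) equals $\frac2e-\frac\pi3-\kappa e^{-3/2}$, where
\[
\kappa=\int_0^\infty\Big(\frac1r-\arcsin\min\Big(1,\frac1r\Big)\Big)\sqrt r\,dr .
\]
Integrating by parts and putting $t=r^{-2}$ gives a Beta integral:
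\[
\kappa=-\frac13B\Big(-\frac14,\frac12\Big)=\frac{4\sqrt\pi\,\Gamma(3/4)}{3\,\Gamma(1/4)}=0.7987\ldots\qedhere
\]
\end{proof}

The next lemma is where the geometry of the exceptional groups enters. Put
\[
\Psi(c)=\frac\pi2\log\frac1c+c-0.24\,c^2-0.048 .
\]
Let $k\ne1$ be a rotation of angle $\phi_k\in(0,\pi]$. Let $\Pi_k$ be the projection on the plane orthogonal to its axis, and put $\nu_k=1/(2\sin(\phi_k/2))$. Thus $|v-kv|=|\Pi_kv|/\nu_k$.

\begin{lemma}\label{groupsum}
Let $\Gamma\subset\Gamma'$ be $D_p\subset D_{2p}$ or $T\subset O$. Let $l$ be a half-turn axis of $\Gamma'$ which is not an axis of $\Gamma$, and let $a$ be a unit vector lying on no axis of $\Gamma$. Let $c_k$ be the length of the image under $\Pi_k$ of a unit vector of $l$, and put $e_k=|\Pi_ka|$. Then
\[
\sum_{k\in\Gamma\minus\{1\}}\nu_k\big(\Psi(c_k)-0.798\,e_k^{-3/2}\big)<0 .
\]
\end{lemma}

\begin{proof}
We have $\Psi(1)=0.712$, $\Psi(2^{-1/2})<1.084$ and $\Psi(3^{-1/2})<1.313$.

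\emph{The groups $D_2$ and $T$.} We may take $l=\RR(1,1,0)$. For the three half-turns, the values of $c_k$ are $1,2^{-1/2},2^{-1/2}$. For the eight rotations of order $3$ in $T$ they are $1$ and $3^{-1/2}$, four times each. On each of these two sets $\nu_k$ is constant, the mean of $\Psi(c_k)$ is less than $1.02$, and the mean of $e_k^2$ is $2/3$. By Jensen's inequality, the mean of $0.798\,e_k^{-3/2}$ is at least $0.798\,(3/2)^{3/4}>1.08$.

\emph{The groups $D_p$ with $p\ge3$.} Take the principal axis vertical. The $p$ horizontal half-turns have total weight $\sum\nu_k=p/2$. The rotations about the vertical axis have $c_k=1$ and total weight $\lambda p/2$. By the Cauchy--Schwarz inequality,
\[
\lambda=\frac1p\sum_{j=1}^{p-1}\frac1{\sin(\pi j/p)}\ge\frac{(p-1)^2}p\tan\frac\pi{2p}\ge\frac\pi2\Big(1-\frac1p\Big)^2 .
\]
So $\lambda>0.76$ for all $p\ge3$ (for $p=3$ use the middle expression), and $\lambda>1.2$ for $p\ge8$.

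For the horizontal half-turns, the $c_k$ are the numbers $\sin\frac{(2j-1)\pi}{2p}$, $1\le j\le p$. Their product is $2^{1-p}$, their sum is $1/\sin\frac\pi{2p}$, and their mean square is $1/2$. Hence the mean of $\Psi(c_k)$ over them is
\[
\overline\Psi=\frac\pi2\Big(1-\frac1p\Big)\log2+\frac1{p\sin(\pi/2p)}-0.168 .
\]
The first term increases with $p$ and the second decreases. Thus $\overline\Psi<1.433$ for $3\le p\le7$, and $\overline\Psi<1.563$ for $p\ge8$.

Let $t\in(0,1]$ be the squared length of the horizontal part of $a$. For the vertical axis, $e_k^2=t$. For the horizontal axes, $e_k^2=1-x_j$ with $x_j=t\cos^2(\phi-\pi j/p)$ for some $\phi$. Since $p\ge3$, the $x_j$ have mean $t/2$ and mean square $3t^2/8$.

The function $((1-x)^{-3/4}-1)/x$ is convex, because its Taylor coefficients are positive. Apply Jensen's inequality to it with weights proportional to $x_j$. This shows that the mean of $(1-x_j)^{-3/4}$ is at least $\frac13+\frac23(1-\frac34t)^{-3/4}$. So it is enough to prove
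\[
0.798\Big(\lambda t^{-3/4}+\frac13+\frac23\Big(1-\frac{3t}4\Big)^{-3/4}\Big)-0.712\,\lambda>\overline\Psi .
\]
The left side increases with $\lambda$, since $t\le1$. We may therefore replace $\lambda$ by $0.76$ if $p\le7$, and by $1.2$ if $p\ge8$. By H\"older's inequality the left side is at least
\[
0.798\Big(\frac13+\Big[\big((3/4)^{3/4}\lambda\big)^{4/7}+(2/3)^{4/7}\Big]^{7/4}\Big)-0.712\,\lambda .
\]
This exceeds $1.44$ for $\lambda=0.76$, and exceeds $1.58$ for $\lambda=1.2$.
\end{proof}

\begin{propo}\label{newton}
If $\alpha=1$, no cluster of a local minimizer at an isolated collision time is exceptional.
\end{propo}

\begin{proof}
Suppose that $\kk$ is such a cluster. Put $s=s^+$ and $r_i=|s_i|$, and use the time variable $\theta=2t/3$. Since $U(s)=\frac29\|s\|^2$, every path $y$ satisfies
\[
\frac{L(y)}{U(s)}=\frac{\|dy/d\theta\|^2}{\|s\|^2}+\frac{U(y)}{U(s)} .
\]
For positive times the blow-up is $\bar q=us$, with $d\theta=\sqrt u\,du$. The integral of $L(\bar q)/U(s)$ in $\theta$ over $0\le u\le1$ equals $4$.

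\emph{Step 1: the competitor.} In each non-central $K$-orbit choose an index $i$ and an independent copy $Z_i$ of $Z$. Put $Z_{ki}=\rho(k)Z_i$ for $k\in K$. Let
\[
R(w)=\Big(\frac{46}{45}-\frac15\Big(w-\frac23\Big)^2\Big)^2,\qquad\bar R=\int_0^1R=\frac{10131}{10125},\qquad f(w)=\frac1{\bar R}\int_0^wR .
\]
Note that $R(1)=1$. The central body, if there is one, stays at $0$. Every other body runs through two consecutive arcs:
\begin{align*}
y_i&=f(w)s_i+r_iR(w)M_{l_i}(w)Z_i,&&0\le w\le1,&&d\theta=R(w)\,dw;\\
y_i&=us_i+r_iZ_i,&&1\le u<\infty,&&d\theta=\sqrt u\,du .
\end{align*}
This is a locally Lipschitz path in $X_\kk^K$, and $y_i(0)\in l_i$. Since $H=KH_i$, we have $y(0)\in X_\kk^H$. So $y$ extends to negative times by $y(-t)=hy(t)$, with $h\in H\minus K$.

The second arc is a translate of $\bar q$ with a constant time delay, and $L(\bar q)\to0$ at infinity. Hence $\varphi=y-\bar q$ is bounded, and the integral in \ref{test} tends to $3U(s)\Delta$, where
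\begin{gather*}
\Delta=\int_0^1\frac{\|dy/dw\|^2}{R\,\|s\|^2}dw-4+\frac1{U(s)}\sum_{i<j}m_im_jV_{ij},\\
V_{ij}=\int_0^1\frac{R\,dw}{|y_{ij}|}+\int_1^\infty\Big(\frac1{|y_{ij}|}-\frac1{u|s_{ij}|}\Big)\sqrt u\,du .
\end{gather*}
If $\Delta<\infty$, then $y$ is collisionless, because $1/|y_{ij}|$ is not integrable near a zero of the Lipschitz function $y_{ij}$. To contradict \ref{test} it is therefore enough to show that $\EE\Delta<0$.

\emph{Step 2: the kinetic term.} The vector $Z$ has mean $0$ and covariance $\frac13\mathrm{Id}$. With $v=w-\frac23$, the expectation of the first term of $\Delta$ is
\begin{align*}
\frac1{\bar R}+\int_0^1\frac{[((2-w)R)']^2+2[(wR)']^2}{3R}\,dw
&=\frac1{\bar R}+\int_0^1\Big(\Big(v^2+\frac89\Big)\frac{R'^2}R+2vR'+R\Big)dw\\
&=\frac{10125}{10131}+\frac{816-1752+10131}{10125}<1.91 .
\end{align*}
It remains to prove
\begin{equation}\label{goal}
\sum_{i<j}m_im_j\,\EE V_{ij}\le2.09\sum_{i<j}\frac{m_im_j}{|s_{ij}|}.
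\end{equation}

\emph{Step 3: pairs in different $K$-orbits.} Let $r_i\ge r_j$ and condition on $Z_j$. By \ref{spheroid}(a) and the first formula of \eqref{classical}, $\EE V_{ij}\le2\log2/r_i$.

The orbit of $s_j$ has barycentre $0$. So as $j$ runs through this orbit, the mean of $|s_{ij}|^2$ is $r_i^2+r_j^2\le2r_i^2$. By Jensen's inequality, the mean of $1/|s_{ij}|$ is at least $1/(\sqrt2\,r_i)$. The masses are constant on orbits, and $2\sqrt2\log2<1.97$. Hence \eqref{goal} holds for the sums over these pairs.

\emph{Step 4: pairs in the same $K$-orbit.} Fix a non-central $i$. The other bodies of its orbit are the $j=ki$ with $k\in\rho(K)\minus\{1\}$. Use the notation of \ref{groupsum} with $l=l_i$ and $a=s_i/r_i$. Then
\[
|y_{ij}|=\frac{|\Pi_ky_i|}{\nu_k},\qquad\frac1{|s_{ij}|}=\frac{\nu_k}{r_ie_k}.
\]
We have $\frac\pi2\log2-\frac\pi3<0.042\le0.09/e_k-0.048$. So \ref{spheroid}(b) and (c) give
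\[
\EE V_{ij}\le\frac{2.09}{|s_{ij}|}+\frac{\nu_k}{r_i}\big(\Psi(c_k)-0.798\,e_k^{-3/2}\big).
\]
By \ref{groupsum}, the last terms have a negative sum over $k$. This proves \eqref{goal}, and so $\EE\Delta<1.91-4+2.09=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thA}]
By \ref{walls}, $G$ has no walls if it is not fully uncoercive. By Theorem~\ref{thB} and its proof, all collision times of the minimizer are isolated and all its colliding clusters are exceptional. By \ref{newton} there are none.
\end{proof}

\section{Some examples}

\begin{example}
In the plane, let $\sigma$ be any involution of the indices that preserves the masses, and impose $x_{\sigma i}(-t)=\overline{x_i(t)}$. For period $2\pi$ and non-integer angular speed the action is coercive. If $\sigma\neq1$, the isotropy group of time $0$ has no rotating circle and acts non-trivially on the indices. By Theorem~\ref{thB}, local minimizers are collisionless for all $n$ and all $\alpha$. For $n=3$ this is the isosceles group of \cite{BFT}.
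\end{example}

\begin{example}\label{ex:tetra}
Take any number of free orbits of the tetrahedral group $T$, each with its own mass. For the $a$-th orbit choose two distinct lines $l_a,l_a'$ among the six half-turn axes of $O$ that are not axes of $T$. Require one body of the orbit to lie on $l_a$ at time $0$ and on $l'_a$ at time $1$.

Each end defines an extension of the action of $T$ to an action of $O$ containing time reflections. For a suitable integer period, the two copies of $O$ generate a finite symmetry group. It is not bound to collisions, and the action is coercive because $l_a\cap l'_a=0$. By Theorem~\ref{thA}, every minimizer of the Newtonian action is a collisionless periodic solution. At times $0$ and $1$ there is neither a rotating circle nor an index with trivial isotropy, so \cite{FT,F} do not apply.
\end{example}

\begin{example}\label{ex:static}
An exceptional cluster may have no V-variation. Take a single orbit in \ref{ex:tetra}, with $l_1=\RR(1,1,0)$. Let $s^+$ be a regular icosahedron, with $s_1^+$ proportional to $(1,-\frac{1+\sqrt5}2,0)$. Every $\delta\in X_\kk^H$ has $\delta_1=(c,c,0)$.

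Let $j$ and $j'$ be the images of the index $1$ under the half-turns about the first two coordinate axes. If $c\ne0$, then for one of the pairs $(1,j)$ and $(1,j')$ the relative displacement is a negative multiple of the relative position. Hence $\Phi^+(\delta)=+\infty$. For $\alpha\ge1$ the integral really diverges, so constant displacements cannot prove \ref{newton}.
\end{example}

\begin{example}\label{ex:wall}
Let $3/2\le\alpha<2$ and $\omega=0$. Take three bodies in the plane, with masses $m,m,1$ and period $2$. Let $G$ be the group of order $4$ which imposes
\[
x_1=(\xi_1,\eta),\qquad x_2=(\xi_1,-\eta),\qquad x_3=(\xi_3,0),
\]
with $\xi_1,\xi_3$ odd and $\eta$ even in $t$. It is not bound to collisions, and the pair $1,2$ is a wall. We claim that for small $m$ it has a colliding local minimizer.

Put $z=x_1-x_3=(\xi,\eta)$, so that $\xi(0)=\xi(1)=0$. On loops with centre of mass $0$ the action is $4m\mathcal B_m(z)$, where
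\[
\mathcal B_m(z)=\int_0^1\Big(\frac{\dot\xi^2}{2+4m}+\frac{\dot\eta^2}2+\frac1{|z|^\alpha}+\frac m{2|2\eta|^\alpha}\Big)dt .
\]
This functional is coercive on the weakly closed set $\{\eta(0)\ge0\ge\eta(1)\}$, so it has a minimizer $z_m$ there. Since $\eta$ vanishes somewhere, $z_m$ has a collision. If $z_m(0)\neq0$ and $z_m(1)\ne0$, then $z_m$ is interior to the set and gives a local minimizer in $\Lambda^G$.

Let $z$ vanish at an endpoint, and put $r_0=\max|z|$. Put
\[
a=\int_0^1\sqrt{2(r^{-\alpha}-1)}\,dr .
\]
The inequality $\frac12|\dot z|^2+|z|^{-\alpha}-r_0^{-\alpha}\ge|\dot z|\sqrt{2(|z|^{-\alpha}-r_0^{-\alpha})}$ gives $\mathcal B_0(z)\ge ar_0^\beta+r_0^{-\alpha}$. Since $a\beta\le\sqrt2<\alpha$, this bound decreases on $0<r_0\le1$. So for every $r_0$ it is at least $a$, and
\[
(1+2m)\mathcal B_m(z)\ge\mathcal B_0(z)\ge a\ge\sqrt2\Big(\frac1\beta-\frac1{2-\beta}\Big)>4.8 .
\]

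On the other hand, the half-circle $0.6(\sin\pi t,\cos\pi t)$ has $\mathcal B_0<4.6$. Reparametrize it on a small interval around $t=\frac12$, so that $|\eta|$ is comparable to $|t-\frac12|^\gamma$. This keeps $\mathcal B_0<4.6$ and makes $\int|\eta|^{-\alpha}$ finite. Hence $\mathcal B_m(z_m)<4.7$ for small $m$, and the claim follows.

By \ref{walls} this group is fully uncoercive. The three-body statement \cite[Theorem B]{BFT} has to be read with such a group left out.
\end{example}

\end{document}
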